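\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Uniqueness of solitary water waves with vorticity]{Uniqueness, Non-degeneracy and the Global Branch of Solitary Water Waves of Arbitrary Amplitude on Flows with Favourable Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the unidirectional solitary gravity waves on a class of rotational flows. The vorticity is a non-negative, non-increasing and convex function of the stream function. Its value on the free surface is at most $1$, in units where gravity and the flux equal $1$, and it may be arbitrarily large below the surface. We prove that every crest speed between zero and the critical speed belongs to exactly one solitary wave, and that there are no others. The waves form a single analytic curve, without secondary bifurcations, which joins the critical laminar flow to a wave with a stagnant crest. The proof continues an arbitrary wave to the small-amplitude regime. The non-degeneracy needed for this comes from a Rellich identity whose multiplier is built from the momentum flux. Existence, non-existence and multiplicity results for a prescribed Froude number follow.
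\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Solitary water waves of large amplitude have been known to exist since the work of Amick and Toland in 1981, \cite{AT}. On flows with vorticity, small solitary waves were constructed by Hur \cite{Hur} and by Groves and Wahl\'en \cite{GW}, and global continua by Wheeler \cite{W1}; see \cite{CWZ} for a recent contribution. Kozlov, Lokharu and Wheeler \cite{KLW}, completing a line of work begun by Craig and Sternberg \cite{CS}, showed that all unidirectional solitary waves are supercritical, symmetric and monotone.

These results do not say how many solitary waves there are. Is the known continuum a curve? Does it have secondary bifurcations? Does it contain every solitary wave? Kozlov, Kuznetsov and Lokharu \cite{KKL} proved uniqueness when the Bernoulli constant is close to its critical value. At large amplitude this constant no longer determines the wave, as Plotnikov \cite{Pl} showed for irrotational flows and Kozlov \cite{K1,K2} for rotational ones. Their arguments produce degenerate waves, but leave open whether the continuum turns or splits there. For irrotational periodic waves on deep water, Kobayashi \cite{Ko1,Ko2} gave computer-assisted uniqueness proofs based on Nekrasov's equation, which is not available in the presence of vorticity. We know of no global uniqueness theorem for solitary waves on a rotational flow of finite depth.

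The purpose of this paper is to answer the three questions for every smooth vorticity function $\omega:[0,1]\to\R$ with
$$
\omega\ge0,\qquad \omega'\le0,\qquad \omega''\ge0,\qquad \omega(1)\le1 .
$$
Here the stream function equals $0$ on the bed and $1$ on the surface, and gravity equals $1$. Theorem \ref{main} states that {\bf a solitary wave is determined by the fluid speed at its crest}, and that all solitary waves lie on one analytic curve parameterized by this speed. There is no restriction on the amplitude. Theorems \ref{froude} and \ref{highest} describe the Froude number along the curve and the wave in which the curve ends.

Our strategy is taken from Hajaiej and Song \cite[Section 2]{HS}, who used it for ground states of Schr\"odinger equations, following the earlier continuation arguments of \cite{FL,FLS}. One shows that every solution is non-degenerate. By compactness, every solution then lies on a global branch, and uniqueness at one end of the parameter range spreads to the whole range. A prescribed quantity (the mass in \cite{HS}, the Froude number here) is afterwards studied as a function on the branch.

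In \cite{HS}, non-degeneracy is deduced from the fact that the Morse index is one. This fails for steep water waves \cite{Pl,K1}, and we replace it as follows. Let $(u,-v)$ be the velocity and $\psi$ the stream function. In the linearized problem, the vertical displacement $\xi$ of the streamlines solves $\dv(u^2\nabla\xi)=0$, whatever the vorticity. We apply a Rellich identity to this equation, with the vector field
$$
\frac1{2Z},\qquad Z=\frac12(u+iv)^2+\int_1^\psi\omega(p)\,dp .
$$
The function $Z$ is made of components of the momentum flux, and it satisfies $\partial Z/\partial\bar z=\omega v$. For $\omega\ge0$, this failure of holomorphy is exactly paid for by the shear of $u$. The remaining terms have a sign because of two pointwise inequalities, which we prove for every solitary wave by maximum principles.

Two further debts should be recorded. The idea that a Rellich-type identity can force a solution of a linear problem to vanish when it vanishes at the centre of symmetry comes from Frank, Lenzmann and Silvestre \cite{FLS}, who built on \cite{CaSo}. Maximum principles for derivatives of the velocity were used by Amick \cite{Am}. For favourable vorticity, Strauss and Wheeler \cite{SW} used them, under sign conditions of the above kind, to bound the slope by $45^\circ$. Our Lemma \ref{lemA} is close to their work. We need it in a quantitative form, and for waves that are not known to be connected to a laminar flow, so we prove it in full. The multiplier $1/(2Z)$ and Lemma \ref{lemB} are the main new ingredients.

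\begin{remark}
We do not treat adverse vorticity, periodic waves, or constant vorticity larger than $1$. The wave in Theorem \ref{highest} is shown to be the only stagnant limit of regular solitary waves. We do not claim that it is unique among all weak solutions.
\end{remark}

Section \ref{AF} contains the abstract framework. Section \ref{setting} introduces the water wave problem and states the main theorem. The pointwise inequalities are proved in Section \ref{pointwise}, the non-degeneracy in Section \ref{nondeg} and the uniqueness in Section \ref{branch}. Section \ref{appl} gives the applications, and Appendix \ref{app} records a standard regularity estimate.

\section{\textbf{Abstract Framework}}\label{AF}

This section puts the scheme of \cite[Section 2]{HS} in a form that needs no variational structure. Let $\mathcal X,\mathcal Y$ be Banach spaces and let $\mathcal O\subset\mathcal X$ be open. Let $\mathcal F:\mathcal O\to\mathcal Y$ and $\nu:\mathcal O\to\R$ be real-analytic. Put $\mathcal M=\mathcal F^{-1}(0)$, and suppose that $\nu(\mathcal M)\subset(a,b)$. We use three hypotheses.

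$(H_1)$ At every point of $\mathcal M$, $(D\mathcal F,D\nu):\mathcal X\to\mathcal Y\times\R$ is an isomorphism.

$(H_2)$ For every compact $I\subset(a,b)$, the set $\{m\in\mathcal M:\nu(m)\in I\}$ is compact.

$(H_3)$ $\mathcal M\ne\emptyset$, and there are $\delta>0$ and a continuous $Q:\mathcal M\to(0,\infty)$ such that $Q$ is injective on $\{Q<\delta\}$ and $Q(m)\to0$ as $\nu(m)\to b$.

A \emph{branch} is a continuous map $\lambda\mapsto m_\lambda\in\mathcal M$ on an open interval, with $\nu(m_\lambda)=\lambda$.

\begin{theorem}\label{abs}
Assume $(H_1)$ and $(H_2)$. Then every point of $\mathcal M$ lies on exactly one branch defined on $(a,b)$, and this branch is real-analytic.
\end{theorem}

\textit{Proof.} By $(H_1)$ and the inverse function theorem, $\mathcal M$ is, near each of its points, an analytic curve parameterized by $\nu$. Hence two branches that meet agree on their common interval. Let $(a',b')$ be the maximal interval of the branch through a given point, and suppose that $b'<b$. By $(H_2)$, there are $\lambda_n\to b'$ such that $m_{\lambda_n}\to m'\in\mathcal M$. For large $n$, $m_{\lambda_n}$ lies on the local curve through $m'$, which therefore prolongs the branch. Thus $b'=b$, and likewise $a'=a$. \qed\vskip 5pt

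\begin{corollary}[Uniqueness]\label{absuni}
Assume $(H_1)$--$(H_3)$. Then $\nu:\mathcal M\to(a,b)$ is a bijection with a real-analytic inverse.
\end{corollary}

\textit{Proof.} Along a branch defined on $(a,b)$, $Q$ is positive and continuous and tends to $0$ at $b$. So it takes all small positive values. By $(H_3)$, any two such branches meet. By Theorem \ref{abs}, they coincide. \qed\vskip 5pt

\section{\textbf{Solitary Water Waves with Vorticity}}\label{setting}

\subsection{The problem and the main result}

In units where gravity and the flux equal $1$, a steady wave is a solution of
\begin{equation}\label{ww}
\left\{\begin{array}{ll}
\Delta\psi+\omega(\psi)=0 & \text{in } D=\{0<y<\eta(x)\},\\
\psi=0 & \text{on } y=0,\\
\psi=1,\quad \frac12|\nabla\psi|^2+y=R & \text{on } y=\eta(x),
\end{array}\right.
\end{equation}
where the Bernoulli constant $R$ is not prescribed. The following hypotheses are in force from now on.

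$(\omega_1)$ $\omega\in C^\infty[0,1]$, $\omega\ge0$, $\omega'\le0$ and $\omega''\ge0$.

$(\omega_2)$ $\omega(1)\le1$.

Put $\Omega(p)=\int_1^p\omega\le0$. We consider unidirectional flows, for which $\psi_y>0$. The height function $h$, defined on $\Sigma=\R\times[0,1]$ by $\psi(x,h(x,p))=p$, then solves the equivalent problem
\begin{equation}\label{height}
\left\{\begin{array}{ll}
\Big(\dfrac{1+h_x^2}{2h_p^2}+\Omega(p)\Big)_p-\Big(\dfrac{h_x}{h_p}\Big)_x=0 & \text{in }\Sigma,\\[8pt]
\dfrac{1+h_x^2}{2h_p^2}+h-R=0 & \text{on } p=1,
\end{array}\right.
\end{equation}
with $h=0$ on $p=0$. The solutions that do not depend on $x$ are the laminar flows. They are indexed by their surface speed $s>0$:
$$
U(p;s)=\sqrt{s^2-2\Omega(p)},\qquad H(p;s)=\int_0^p\frac{dp'}{U(p';s)} .
$$
Their depth $d$, Bernoulli constant $R$ and Froude number $F$ are given by
$$
d(s)=H(1;s),\qquad R(s)=\frac{s^2}2+d(s),\qquad F(s)^{-2}=\int_0^1U(p;s)^{-3}\,dp .
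$$
The function $F$ increases strictly from $0$ to $\infty$. The \emph{critical speed} $s_*$ is defined by $F(s_*)=1$. Since $R'(s)=s(1-F^{-2})$, the function $R$ decreases on $(0,s_*]$ and increases on $[s_*,\infty)$.

Fix $\alpha\in(0,1)$. All H\"older norms on $\Sigma$ and $\R$ are global.

\begin{definition}
A solitary wave is a solution $h=H(\cdot\,;s)+w\in C^{2,\alpha}(\Sigma)$ of \eqref{height}, with $R=R(s)$ for some $s>0$, such that $\inf h_p>0$, $w\not\equiv0$, and $w\to0$ uniformly as $|x|\to\infty$. Its Froude number is $F(s)$.
\end{definition}

By Lemma \ref{reg} and interpolation, all derivatives of $w$ are bounded and tend to $0$ at infinity.

Let $\mathcal X_0$ be the space of $w\in C^{3,\alpha}(\Sigma)$ that are even in $x$, vanish on $p=0$ and tend to $0$ at infinity. Let $\mathcal Y$ be the space of pairs in $C^{1,\alpha}(\Sigma)\times C^{2,\alpha}(\R)$ that are even and tend to $0$ at infinity. Put $\mathcal X=\mathcal X_0\times\R$ and
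$$
\mathcal O=\{(w,s)\in\mathcal X:\ w\ne0,\ s>s_*,\ \inf(H_p+w_p)>0\}.
$$
Let $\mathcal F(w,s)\in\mathcal Y$ be the pair of left-hand sides of \eqref{height}, with $h=H(\cdot\,;s)+w$ and $R=R(s)$. Let $\nu(w,s)=1/h_p(0,1)$. Both maps are real-analytic on $\mathcal O$. We use three published results.

$(K_1)$ (\cite{KLW}) Every solitary wave has $F>1$. After a translation it is even in $x$, and $h_x<0$ for $x>0$, $0<p\le1$.

$(K_2)$ (\cite{KKL}; see also \cite{Hur,GW}) There is $\delta>0$ such that, for $0<R-R(s_*)<\delta$, there is exactly one even solitary wave with Bernoulli constant $R$ and $|\eta'|\le1$.

$(K_3)$ (\cite{W1}) At an even solitary wave with $F>1$, the operator $D_w\mathcal F:\mathcal X_0\to\mathcal Y$ is Fredholm of index $0$.

We always place the crest at $x=0$. By $(K_1)$, $\mathcal M=\mathcal F^{-1}(0)$ is then the set of all solitary waves, and $\nu$ is the fluid speed at the crest. We can now state the main theorem.

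\begin{theorem}\label{main}
Assume $(\omega_1)$ and $(\omega_2)$.

$(i)$ For every $\nu\in(0,s_*)$ there is, up to translation, exactly one solitary wave $(w_\nu,s_\nu)$ with crest speed $\nu$. There is none with crest speed $\nu\ge s_*$.

$(ii)$ The map $\nu\mapsto(w_\nu,s_\nu)\in\mathcal X$ is real-analytic. As $\nu\to s_*$, the amplitude tends to $0$ and $s_\nu\to s_*$.
\end{theorem}

\begin{remark}
The hypotheses describe a wave that travels with a current whose shear is strongest at the bed. They hold for every constant in $[0,1]$, for $A+B(1-p)^n$ with $0\le A\le1$, $B\ge0$ and $n\in\mathbb N$, and for $e^{B(1-p)}$ with $B\ge0$. So no norm of $\omega$ is required to be small.
\end{remark}

\subsection{Elementary bounds}

For a solitary wave we write
$$
u=\psi_y,\quad v=\psi_x,\quad u+iv=qe^{i\theta},\quad t=\frac vu=\tan\theta,\quad E=\frac{q^2}2+\Omega(\psi).
$$
Let $D_+$ and $\Gamma_+$ be the parts of $D$ and of the surface where $x>0$. We call the segment $\{0\}\times[0,\eta(0)]$ the axis. We have
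\begin{equation}\label{uv}
u_x=v_y,\qquad u_y+v_x=-\omega,\qquad (\Delta+\omega')u=(\Delta+\omega')v=0,
\end{equation}
where $\omega$ and its derivatives are evaluated at $\psi$. By $(K_1)$, $v>0$ in $D_+\cup\Gamma_+$, while $v=0$ on the axis and on the bed. Hence $v_x\ge0$ on the axis, and $u_x=v_y\ge0$ on the bed for $x\ge0$. Along the surface, $\eta'=-t$ and $q$ increases from $\nu$ to $s$. The amplitude is
$$
a=\eta(0)-d(s)=\tfrac12(s^2-\nu^2).
$$

It is classical that the flow force
$$
\mathcal S=\int_0^{\eta(x)}\Big(R-y+\frac{u^2-v^2}2-\Omega(\psi)\Big)dy
$$
does not depend on $x$. For a laminar flow it equals $\mathcal S(s)=\frac12d^2+\int_0^1U\,dp$.

The next two lemmas are variants of known facts; see \cite{W2}.

\begin{lemma}\label{conj}
Two different laminar flows cannot have the same Bernoulli constant and the same flow force. This includes the flow with $s=0$ when $d(0)<\infty$.
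\end{lemma}

\textit{Proof.} If $s_1<s_2$ and $R(s_1)=R(s_2)$, then $s_1<s_*<s_2$. Since $\mathcal S'(s)=d(s)R'(s)$ and $d$ is strictly decreasing,
$$
\mathcal S(s_2)-\mathcal S(s_1)=\int_{s_1}^{s_2}\big(d(s)-d(s_*)\big)R'(s)\,ds<0 .
$$
\qed\vskip 5pt

\begin{lemma}\label{elem}
Every solitary wave satisfies:

$(i)$ $\nu^2\le2E\le s^2$ on the axis;

$(ii)$ $R(s)\le R(\nu)$ and $\nu<s_*$;

$(iii)$ $s^3\le F^2<2$ and $\omega(1)s<\frac{15}{16}$.
\end{lemma}

\textit{Proof.} On the axis $E_y=-uv_x\le0$, and on the bed $E_x=uu_x\ge0$ for $x\ge0$. So $2E$ increases from $\nu^2$ to $s^2$ as we go down the axis and then along the bed. This proves $(i)$.

Regard $u$ on the axis as a function of $p$. By $(i)$, $U(p;\nu)\le u\le U(p;s)$. Hence $\eta(0)=\int_0^1u^{-1}dp\le d(\nu)$, and $R(s)=\frac12\nu^2+\eta(0)\le R(\nu)$. Since $\nu<s$, this forces $\nu<s_*$.

Now write $U=U(\cdot\,;s)$. Comparing the flow force and the depth at $x=0$ and at infinity, we get
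$$
a^2=\int_0^1\frac{(U-u)^2}{u}\,dp,\qquad a=\int_0^1\frac{U-u}{uU}\,dp .
$$
The Cauchy--Schwarz inequality, together with $u\le U$ and $U\ge s$, gives
$$
1\le\int_0^1\frac{dp}{uU^2}=F^{-2}+\int_0^1\frac{U-u}{uU^3}\,dp\le F^{-2}+\frac a{s^2}<F^{-2}+\frac12 .
$$
Thus $F^2<2$. Also $s^3\le F^2$, because $U\ge s$.

Finally, $\omega\ge\omega(1)$ gives $U^2\ge s^2+2\omega(1)(1-p)$. With $b=\omega(1)s$, integration yields
$$
4>2F^2\ge s^3+2b+\sqrt{s^3(s^3+2b)} .
$$
If $b\ge\frac{15}{16}$, then $s\ge\frac{15}{16}$ by $(\omega_2)$. So $s^3>0.8$ and $s^3+2b>2.6$, and the right-hand side exceeds $2.6+1.4=4$. This is a contradiction. \qed\vskip 5pt

\section{\textbf{Two Pointwise Inequalities}}\label{pointwise}

Fix a solitary wave, and put
$$
W=u+iv,\qquad Z=\tfrac12W^2+\Omega(\psi),\qquad \Phi=v_y+iv_x,
$$
$$
\Xi=\re(\Phi\overline Z)=(E-v^2)u_x+uvv_x .
$$

\begin{theorem}\label{ineq}
In $\overline{D_+}$ we have
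$$
u_x\ge0,\qquad \nu\le u\le U(0;s),\qquad 2E\ge\nu^2,\qquad 0\le t<1,\qquad \Xi\ge0 .
$$
\end{theorem}

The proof takes three lemmas. The first collects identities on the surface. Let $\T=u\partial_x-v\partial_y$ and $\N=v\partial_x+u\partial_y$. On the surface, $\T$ is tangent and $\N$ is an outward normal. In $D_+\cup\Gamma_+$ define
$$
r=\frac{v_y}v,\quad \ell=\frac{v_x}v,\quad k=-q^2r,\quad c=\cos2\theta,\quad \beta=\omega(1)u,
$$
$$
\mathcal B=2u\,\N-\frac{u^2-v^2}{v}\,\T .
$$
By Lemma \ref{elem} $(iii)$,
\begin{equation}\label{beta}
0\le\beta\le\tfrac{15}{16}\cos\theta\qquad\text{on }\Gamma_+ .
\end{equation}

\begin{lemma}\label{surf}
On $\Gamma_+$ we have
\begin{gather}
2\Xi=(1-\beta)v,\label{s1}\\
2u^2\,\mathcal Br=(k-1)(k-1-\beta)+4(1-\beta)k\cos^2\theta-4u^4\omega'(1),\label{s2}\\
\T t=\frac{q^2}{2u^3}(c+k-\beta),\qquad
\frac{\mathcal Bt}{t}=2-\frac{2c\,(c+k-\beta)}{\sin^22\theta}.\label{s3}
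\end{gather}
\end{lemma}

\textit{Proof.} Apply $\T$ to the Bernoulli condition, use \eqref{uv} and divide by $v$. This gives
\begin{equation}\label{bern}
(u^2-v^2)r+2uv\ell+\omega u=1,
\end{equation}
which is \eqref{s1}. Put $A_1=ur+v\ell$ and $A_2=u\ell-vr$. Then $A_1^2+A_2^2=q^2(r^2+\ell^2)$, and by \eqref{uv} and \eqref{bern},
\begin{equation}\label{aux}
\begin{gathered}
\T u=v(A_1+\omega),\qquad \T v=vA_2,\\
2uv\ell=1-\beta+ck,\qquad 2uA_1=1-\beta-k .
\end{gathered}
\end{equation}
Applying $\T$ to \eqref{bern}, we obtain
$$
\frac{u^2-v^2}{v}\,\T r+2u\,\T\ell+(2A_1+\omega)(A_1+\omega)+2A_2^2=0 .
$$
Since $(\ell,r)=\nabla\log v$, we have $r_x=\ell_y$ and $\ell_x+r_y=-(\ell^2+r^2+\omega')$. Hence $\N r=-\T\ell-u(\ell^2+r^2+\omega')$. Eliminating $\T\ell$, we find
$$
\mathcal Br=2v^2(\ell^2+r^2)+3\omega A_1+\omega^2-2u^2\omega' .
$$
By \eqref{aux} and $4u^2v^2r^2=(1-c^2)k^2$,
$$
2u^2\mathcal Br=(1-\beta+ck)^2+(1-c^2)k^2+3\beta(1-\beta-k)+2\beta^2-4u^4\omega' .
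$$
This is \eqref{s2}, because $1+c=2\cos^2\theta$.

Next, \eqref{aux} gives $u^2\T t=(u^2-v^2)v\ell-2uv^2r-\omega v^2$. Multiplying by $2u/q^2$, we get
$$
\frac{2u^3}{q^2}\,\T t=c(1-\beta+ck)+(1-c^2)k-(1-c)\beta=c+k-\beta .
$$
Finally, $u\,\N t/t$ equals the left-hand side of \eqref{bern}, so $u\,\N t=t$. Together these prove \eqref{s3}. \qed\vskip 5pt

\begin{lemma}\label{lemA}
There is $r_0>0$ such that $u_x\ge r_0v$ in $\overline{D_+}$. Moreover, $t<1$, $\nu\le u\le U(0;s)$ and $2E\ge\nu^2$ in $\overline{D_+}$.
\end{lemma}

\textit{Proof.} Step 1: the choice of $r_0$.

Let $\bar\theta<\pi/2$ be the maximum of $\theta$ on $\Gamma_+$. For $0\le\theta\le\bar\theta$ and $0\le\beta\le\frac{15}{16}\cos\theta$, consider
$$
P=(k-1)(k-1-\beta)+4(1-\beta)k\cos^2\theta .
$$
If $0\le k<1$, then $P>0$. If $k\ge1$, then $P\ge-\frac14\beta^2+\frac14\cos^2\theta>0$. Also $P\to\infty$ uniformly as $k\to\infty$. By compactness there is $\delta\in(0,\frac1{32})$ such that $P\ge\delta$ for all $k\ge-\delta$. Put $r_0=\delta/s^2$. By \eqref{beta}, \eqref{s2} and $\omega'(1)\le0$,
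\begin{equation}\label{pos}
k>-\delta\quad\text{and}\quad\mathcal Br\ge\frac\delta{2s^2}\qquad\text{on }\Gamma_+\cap\{r<r_0\}.
\end{equation}

Step 2: $u_x\ge r_0v$.

Suppose that this fails somewhere. For $\epsilon>0$ put
$$
\rho=\frac{u_x-r_0v}{v+\epsilon u}.
$$
The denominator is a positive solution of $(\Delta+\omega')\phi=0$, and $(\Delta+\omega')u_x=-\omega''uv\le0$. Hence $\dv((v+\epsilon u)^2\nabla\rho)\le0$ in $D_+$. We have $\rho=0$ on the axis, $\rho\ge0$ on the bed, and $\rho\to0$ at infinity. So $\rho$ attains its negative minimum at a point $z_\epsilon\in\Gamma_+$. There $r<r_0$, $\T\rho=0$, and $\N\rho<0$ by Hopf's lemma. Thus $\mathcal B\rho<0$. Since $\rho=(r-r_0)t/(t+\epsilon)$, we obtain from \eqref{pos} that
\begin{equation}\label{contra}
\frac\delta{2s^2}\le\mathcal Br<(r_0-r)\,\frac{\epsilon}{t+\epsilon}\,\frac{\mathcal Bt}{t}\qquad\text{at }z_\epsilon .
\end{equation}
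In particular $\mathcal Bt>0$ at $z_\epsilon$. As $k-\beta\ge-\frac{31}{32}$ there, \eqref{s3} shows that $\theta(z_\epsilon)\ge\theta_0$ for an absolute constant $\theta_0>0$. The points $z_\epsilon$ therefore stay in a compact subset of $\Gamma_+$. On this set the right-hand side of \eqref{contra} is $O(\epsilon)$, which is a contradiction for small $\epsilon$.

Step 3: the other bounds.

Where $t$ attains its maximum over $\Gamma_+$, we have $\T t=0$. By \eqref{s3}, $\cos2\theta=\beta+q^2r>0$ at this point, so $t<1$ on $\Gamma_+$. Since $\dv(u^2\nabla t)=0$, and $t$ vanishes on the axis, on the bed and at infinity, $t<1$ in $\overline{D_+}$.

Each horizontal section of $D_+$ is an interval that starts on the axis and ends on $\Gamma_+$ or at infinity. Both $u$ and $u^2+2\Omega(\psi)$ are non-decreasing along it. The remaining bounds now follow from Lemma \ref{elem} $(i)$. \qed\vskip 5pt

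For the next lemma let $\partial=\frac12(\partial_x-i\partial_y)$ and $\bar\partial=\frac12(\partial_x+i\partial_y)$. By \eqref{uv},
$$
\partial\psi=-\tfrac i2W,\qquad \partial v=-\tfrac i2\Phi,\qquad \partial W=\Phi+\tfrac i2\omega,\qquad \bar\partial W=-\tfrac i2\omega ,
$$
and therefore
\begin{equation}\label{dbar}
\partial Z=W\Phi,\qquad \bar\partial Z=\omega v,\qquad \bar\partial\Phi=-\tfrac i2\omega'v .
\end{equation}

\begin{lemma}\label{lemB}
$\Xi\ge0$ in $\overline{D_+}$.
\end{lemma}

\textit{Proof.} By Lemma \ref{lemA}, $G=\Xi/u_x$ is smooth on $D_+\cup\Gamma_+$, and
$$
G=E-v^2+\frac{uv_x}r\ge\frac{\nu^2}2-v^2-\frac u{r_0}\max\{-v_x,0\}.
$$
The right-hand side is continuous on $\overline{D_+}$. It equals $\nu^2/2$ on the axis and on the bed, and tends to $\nu^2/2$ at infinity. On $\Gamma_+$ we have $G>0$, by \eqref{beta} and \eqref{s1}. So if the lemma is false, $G$ attains a minimum $-C<0$ in $D_+$.

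Put $\widehat Z=Z+C$. This function does not vanish in $D_+$, because $\im\widehat Z=uv$. Write
$$
K=\frac{\Phi}{\widehat Z}=\Upsilon+i\kappa,\qquad\text{so that}\qquad \Upsilon=\frac{u_x\,(G+C)}{|\widehat Z|^2}\ge0 .
$$
At a zero of $\Upsilon$, the real part of $\Phi=i\kappa\widehat Z$ reads $u_x=-\kappa uv$. Hence $\kappa<0$ near every such point.

Let $L=\frac i2\omega'+\omega K$. By \eqref{dbar}, $\bar\partial K=-vL/\widehat Z$. Applying $\partial$, we get
$$
\tfrac14\Delta K=\frac i2KL+\frac{vW}{\widehat Z}\Big(KL+\frac i2\omega'K-\frac14\omega''\Big)-\frac{\omega v}{\widehat Z}\,\partial K .
$$
Moreover $\partial K=2\partial\Upsilon-\overline{\bar\partial K}$, so that
$$
\frac{\omega v}{\widehat Z}\,\partial K=\frac{2\omega v}{\widehat Z}\,\partial\Upsilon+\frac{\omega v^2}{|\widehat Z|^2}\,\overline L .
$$
Up to terms of order $\Upsilon$, the quantity $L$ is imaginary and $KL=-\omega\kappa^2-\frac12\omega'\kappa$ is real. Also $\re(W/\widehat Z)=u(E+C)/|\widehat Z|^2$. Taking real parts, we find
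$$
\tfrac14\Delta\Upsilon=-\frac{uv\,(E+C)}{|\widehat Z|^2}\Big(\omega\kappa^2+\omega'\kappa+\frac14\omega''\Big)+O(\Upsilon+|\nabla\Upsilon|),
$$
locally uniformly in $D_+$. By $(\omega_1)$, the first term on the right is non-positive where $\kappa<0$. The strong maximum principle then shows that $\Upsilon$ vanishes near each of its zeros. Since $D_+$ is connected, $G\equiv-C$. This contradicts $G>0$ on $\Gamma_+$. \qed\vskip 5pt

\textbf{Proof of Theorem \ref{ineq}.} Combine Lemmas \ref{lemA} and \ref{lemB}. \qed\vskip 5pt

\section{\textbf{The Non-degeneracy}}\label{nondeg}

Let $(w,s)\in\mathcal M$, and let $(\dot w,\dot s)\in\mathcal X$ lie in the kernel of $D\mathcal F(w,s)$. Put
$$
\dot h=\dot w+\dot s\,\partial_sH,\qquad \dot R=R'(s)\dot s,\qquad \dot\nu=D\nu(w,s)(\dot w,\dot s),
$$
$$
\xi(x,y)=\dot h(x,\psi(x,y))-\dot R,\qquad f(x)=\xi(x,\eta(x)).
$$
The next theorem shows that the variation of the crest speed controls the whole perturbation.

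\begin{theorem}\label{nd}
With this notation,
\begin{equation}\label{key}
(1-F^{-2})\,\dot s^2+\int_0^{\eta(0)}\frac{u^2\xi_y^2}{2E}\Big|_{x=0}dy+\int_0^\infty\frac{t(1-t^2)}{q^4}\Big|_{y=\eta}f^2\,dx\le\dot\nu^2 .
\end{equation}
In particular, $\dot\nu=0$ implies $(\dot w,\dot s)=0$.
\end{theorem}

We first write the linearized problem in the fluid domain.

\begin{lemma}\label{lin}
The function $\xi$ is even in $x$ and constant on the bed. It satisfies
\begin{equation}\label{xi}
\dv(u^2\nabla\xi)=0\ \text{ in }D,\qquad u\,\N\xi=\xi\ \text{ on }y=\eta(x),
\end{equation}
and $f(0)=-\nu\dot\nu$. As $x\to\infty$, $f\to-s\dot s$ and $u^2\nabla\xi\to(0,-s\dot s)$ uniformly.
\end{lemma}

\textit{Proof.} We have $h_p=1/u$ and $h_x=-t$. The derivatives in $p$ and $x$ on $\Sigma$ correspond to $u^{-1}\partial_y$ and $\partial_x-t\partial_y$ on $D$. So the variations of $(1+h_x^2)/(2h_p^2)$ and of $h_x/h_p$ are $-u\,\N\xi$ and $u\xi_x$. The second equation of \eqref{height} gives the boundary condition. The first gives
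$$
0=(uv\xi_x+u^2\xi_y)_y+\T(u\xi_x)=\dv(u^2\nabla\xi),
$$
where we used $v_y=u_x$. At the crest, $\dot\nu=-\nu\xi_y$ and $\nu^2\xi_y=\xi$. At infinity, $\dot w$ and its gradient tend to $0$, while $\partial_sH_p=-s/U^3$ and $d'(s)-R'(s)=-s$. \qed\vskip 5pt

\textbf{Proof of Theorem \ref{nd}.} By Theorem \ref{ineq}, $\re(W\overline Z)=uE>0$. So $Z\ne0$ on $\overline{D_+}$, and we may define vector fields $M=(M_1,M_2)$ and $J$ by
$$
M_1+iM_2=\frac1{2Z},\qquad J=u^2\big(2(M\cdot\nabla\xi)\nabla\xi-|\nabla\xi|^2M\big).
$$

Step 1: $\dv J\le0$ in $D_+$.

By \eqref{xi},
\begin{align*}
\dv J={}&u^2\big[(\partial_xM_1-\partial_yM_2)(\xi_x^2-\xi_y^2)+2(\partial_yM_1+\partial_xM_2)\xi_x\xi_y\big]\\
&-2u\,(M\cdot\nabla u)\,|\nabla\xi|^2 .
\end{align*}
The square bracket is at most $2|\bar\partial(M_1+iM_2)|\,|\nabla\xi|^2$. By \eqref{dbar} and $\omega\ge0$, this equals $\omega v|Z|^{-2}|\nabla\xi|^2$. On the other hand, \eqref{uv} gives
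$$
2M\cdot\nabla u=\frac{(E-v^2)u_x-uv\,u_y}{|Z|^2}=\frac{\Xi+\omega uv}{|Z|^2}.
$$
The two terms containing $\omega$ cancel, and Theorem \ref{ineq} yields
$$
\dv J\le-\frac{u\,\Xi}{|Z|^2}\,|\nabla\xi|^2\le0 .
$$

Step 2: the flux through the surface.

On the surface, $M_1+iM_2=W^{-2}$, that is, $M=q^{-4}(u\T-v\N)$. Also $\T\xi=uf'$ and $\N\xi=f/u$. The outward flux of $J$ per unit of $x$ is therefore
\begin{align*}
J\cdot(t,1)&=\frac u{q^4}\big(2u\,\T\xi\,\N\xi-v(\N\xi)^2+v(\T\xi)^2\big)\\
&=\frac{2u^2ff'-tf^2+tu^4f'^2}{q^4}.
\end{align*}
By the Bernoulli condition, $(q^2)'=2t$ along the surface. Hence
$$
J\cdot(t,1)=\Big(\frac{f^2}{q^2}\Big)'+\frac t{q^4}\Big((u^2f'-tf)^2+(1-t^2)f^2\Big).
$$
By Lemma \ref{lin}, the first term integrates over $(0,\infty)$ to $\dot s^2-\dot\nu^2$.

Step 3: conclusion.

On the bed, $M_2=0$ and $\xi_x=0$, so there is no flux. On the axis, $M=(1/(2E),0)$ and $\xi_x=0$, so the outward flux is the second term of \eqref{key}. The flux through the vertical section at $x$ tends, as $x\to\infty$, to
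$$
-\frac1{s^2}\int_0^1\frac{s^2\dot s^2}{U^2}\,\frac{dp}U=-F^{-2}\dot s^2 .
$$
By Step 1 and the divergence theorem, the total outward flux is non-positive. This proves \eqref{key}.

Suppose now that $\dot\nu=0$. Since $F>1$ and $0<t<1$ on $\Gamma_+$, we get $\dot s=0$ and $f\equiv0$. Then $\dot R=0$, and $\xi$ vanishes on $\partial D$ and at infinity. By \eqref{xi} and the maximum principle, $\xi\equiv0$. Hence $\dot w=0$. \qed\vskip 5pt

\section{\textbf{The Global Branch and the Uniqueness}}\label{branch}

It remains to prove compactness. As in \cite{CWW}, it follows from the absence of bores, that is, from Lemma \ref{conj}.

\begin{lemma}\label{comp}
Let $(w_n,s_n)\in\mathcal M$ have crest speeds $\nu_n\to\bar\nu\in(0,s_*)$. Then a subsequence converges in $\mathcal X$ to a point of $\mathcal M$.
\end{lemma}

\textit{Proof.} By Lemma \ref{elem} $(iii)$, we may assume that $s_n\to\bar s\ge s_*$. By Theorem \ref{ineq}, $|\partial_xh_n|\le1$, and $\partial_ph_n$ is bounded above and below by positive constants. By Lemma \ref{reg}, all derivatives of $h_n$ are bounded on $\Sigma$, uniformly in $n$. So a subsequence converges locally smoothly to an even solution $\bar h$ of \eqref{height}. This solution has crest speed $\bar\nu$, Bernoulli constant $R(\bar s)$ and flow force $\mathcal S(\bar s)$.

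Since $\bar h$ is non-increasing in $x>0$, it converges with its derivatives to a laminar flow as $x\to\infty$. By Lemma \ref{conj}, that flow is $H(\cdot\,;\bar s)$. As $\bar\nu<\bar s$, the function $\bar w=\bar h-H(\cdot\,;\bar s)$ is not zero. So $\bar h$ is a solitary wave, and $\bar s>s_*$ by $(K_1)$.

For $|x|\ge x_1$ we have $0\le w_n(x,p)\le w_n(x_1,p)\to\bar w(x_1,p)$, which is small when $x_1$ is large. Thus $w_n\to\bar w$ uniformly on $\Sigma$, and in $\mathcal X_0$ by interpolation. \qed\vskip 5pt

\textbf{Completion of the Proof of Theorem \ref{main}.} By Lemma \ref{elem} $(ii)$, $\nu(\mathcal M)\subset(0,s_*)$. We verify the hypotheses of Section \ref{AF} on this interval.

By $(K_3)$, the operator $(D\mathcal F,D\nu):\mathcal X_0\times\R\to\m\mathcal Y\times\R$ is Fredholm of index $0$. It is injective by Theorem \ref{nd}, so $(H_1)$ holds. Lemma \ref{comp} is $(H_2)$.

For $(H_3)$, take $Q=R(s)-R(s_*)$. Every solitary wave has $|\eta'|<1$, by Theorem \ref{ineq}. Hence $(K_2)$ shows that $\mathcal M\ne\emptyset$ and that $Q$ is injective on $\{Q<\delta\}$. By Lemma \ref{elem} $(ii)$,
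$$
0<Q\le R(\nu)-R(s_*)\to0\qquad\text{as }\nu\to s_* .
$$
Corollary \ref{absuni} now gives $(i)$ and the analyticity in $(ii)$. The last display also shows that $s_\nu\to s_*$, and hence that $a=\frac12(s_\nu^2-\nu^2)\to0$. \qed\vskip 5pt

\section{\textbf{Prescribed Froude Number and the Limiting Wave}}\label{appl}

\subsection{Existence, non-existence and multiplicity}

Write $F_\nu=F(s_\nu)$, $R_\nu=R(s_\nu)$ and $F^*=\sup_\nu F_\nu\le\sqrt2$. Since the branch contains all solitary waves, counting the waves with a given Froude number amounts to studying the function $\nu\mapsto F_\nu$.

\begin{theorem}\label{froude}
Assume $(\omega_1)$ and $(\omega_2)$.

$(i)$ We have $|dR_\nu/d\nu|<1$. As $\nu\to0$, $(s_\nu,R_\nu,F_\nu)$ has a limit $(s_0,R_0,F_0)$, and $F_0>1$.

$(ii)$ Up to translation, the number of solitary waves with Froude number $F$ is finite if $F\ne F_0$. It is at least one if $1<F<F^*$, at least two if $F_0<F<F^*$, and zero if $F>F^*$.

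$(iii)$ The linearization $D_w\mathcal F(w_\nu,s_\nu)$ at fixed Froude number is invertible if and only if $dF_\nu/d\nu\ne0$. Otherwise its kernel is spanned by $dw_\nu/d\nu$. No secondary branch of solitary waves issues from any point of the curve.
\end{theorem}

\textit{Proof.} Apply \eqref{key} to the tangent vector of the branch, for which $\dot\nu=1$. With Lemma \ref{elem} $(iii)$, we get
$$
|\dot R|=s(1-F^{-2})|\dot s|\le s\sqrt{1-F^{-2}}<2^{1/3}\,2^{-1/2}<1 .
$$
So the limits exist. If $F_0=1$, then $Q$ would tend to $0$ at both ends of the branch, contradicting its injectivity on $\{Q<\delta\}$. This proves $(i)$.

The function $F_\nu$ is analytic, exceeds $1$, and has the limits $F_0$ and $1$ at the ends of $(0,s_*)$. This gives $(ii)$.

By $(H_1)$, the kernel of $D\mathcal F$ is spanned by the tangent vector of the branch. Hence $(iii)$ follows from $(K_3)$ and Theorem \ref{main}. \qed\vskip 5pt

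\begin{remark}
For our class of vorticity functions, part $(iii)$ excludes the secondary bifurcations of solitary waves that are left as a possibility in \cite{K1,K2}.
\end{remark}

\subsection{The case when $\nu\to0$}

Let $(\eta_\nu,\psi_\nu)$ be the wave with crest speed $\nu$, and extend $\psi_\nu$ by $1$ above the surface. Compactness arguments give limits only along subsequences. The second term of \eqref{key} shows that the whole family converges.

\begin{theorem}\label{highest}
Assume $(\omega_1)$ and $(\omega_2)$. As $\nu\to0$, $(\eta_\nu,\psi_\nu)$ converges locally uniformly to a Lipschitz pair $(\eta_0,\psi_0)$. We have $\eta_0(0)=R_0$, and $\nabla\psi_0\to0$ at the crest $(0,R_0)$. Away from the crest, $(\eta_0,\psi_0)$ is a smooth solution of \eqref{ww} with $R=R_0$ and without stagnation points. Moreover, $\eta_0\to d(s_0)$ at infinity.
\end{theorem}

\textit{Proof.} By Theorem \ref{ineq}, the family is uniformly Lipschitz. Let $(\eta_0,\psi_0)$ be a limit along a sequence $\nu\to0$, and let $D_0$ be its fluid domain. Then $\eta_0(0)=R_0$, $\eta_0\ge d(s_0)$, and the convergence is locally smooth in $D_0$. By \eqref{uv} and the strong maximum principle, $u_0=\partial_y\psi_0>0$ in $D_0$.

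Step 1: the limit is unique.

Let $\sigma_\nu(p)=1/h_p(0,p)$ be the speed on the axis of the wave with crest speed $\nu$. Then $\partial_\nu\sigma_\nu=-u\xi_y$. Since $E$ and $u$ are uniformly bounded, \eqref{key} gives
$$
\int_0^1(\partial_\nu\sigma_\nu)^2\,dp=\int_0^{\eta_\nu(0)}u^3\xi_y^2\,dy\le C .
$$
So $\sigma_\nu$ converges in $L^2(0,1)$ to a function $\sigma_0$ as $\nu\to0$. On the axis, every limit therefore satisfies
$$
y=\int_0^{\psi_0(0,y)}\frac{dp}{\sigma_0(p)},\qquad \partial_x\psi_0(0,y)=0 .
$$
Two limits thus have the same Cauchy data. By unique continuation, they agree on the intersection of their fluid domains, which is connected. Each stream function is less than $1$ in its own domain and equals $1$ on its own surface, so the surfaces agree as well.

Step 2: $\eta_0(x)<R_0$ for $x\ne0$.

For $y>d(s_\nu)$, the horizontal sections of $D_+$ end on the surface. Since $u_x\ge0$ and $t<1$, the Bernoulli condition gives $v^2\le u^2\le2(R_\nu-y)$ there. Hence $\nabla\psi_0\to0$ as $y\to R_0$.

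Suppose that $\eta_0(x_1)=R_0$ for some $x_1>0$. Then $\eta_0=R_0$ on $(0,x_1)$, and $\psi_0$ is smooth up to this flat segment. The function $v_0=\partial_x\psi_0$ is non-negative for $x>0$, and on the segment $v_0=0$ and $\partial_yv_0=\partial_xu_0=0$. By Hopf's lemma, $v_0\equiv0$. So the limit is the laminar flow with $s=0$. But its Bernoulli constant is $R(s_0)$ and its flow force is $\mathcal S(s_0)$, which contradicts Lemma \ref{conj}.

Step 3: regularity.

Fix $x_1>0$ and choose $y_1\in(\eta_0(x_1),R_0)$. On the axis, $u_y=-v_x-\omega\le0$. So, for small $\nu$ and all points of the fluid with $x\ge x_1$,
$$
u(x,y)\ge u(0,y)\ge u(0,y_1)\ge\tfrac12u_0(0,y_1)>0 .
$$
By Lemma \ref{reg}, the convergence is smooth up to the boundary for $x>x_1$, so the limit solves \eqref{ww} there. As in the proof of Lemma \ref{comp}, it tends to $H(\cdot\,;s_0)$ at infinity. \qed\vskip 5pt

\appendix

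\section{\textbf{Uniform Regularity}}\label{app}

Estimates of the following kind are standard; see \cite{W1}.

\begin{lemma}\label{reg}
Let $h\in C^{2,\alpha}$ solve \eqref{height} on $I\times[0,1]$, where $I$ is an interval, with $h=0$ on $p=0$. Suppose that $\delta\le h_p\le1/\delta$ and $|h_x|\le1/\delta$. Then, at distance at least $\delta$ from the ends of $I$, each derivative of $h$ is bounded by a constant that depends only on $\delta$, $\omega$ and its order.
\end{lemma}

\textit{Proof.} Differentiating \eqref{height}, we see that $\phi=h_x$ is a bounded weak solution of
$$
\Big(\frac{\phi_x}{h_p}-\frac{h_x\phi_p}{h_p^2}\Big)_x+\Big(\frac{(1+h_x^2)\phi_p}{h_p^3}-\frac{h_x\phi_x}{h_p^2}\Big)_p=0 .
$$
It vanishes on $p=0$, and its conormal derivative equals $\phi$ on $p=1$. The coefficient matrix is bounded and has determinant $h_p^{-4}$. The De Giorgi--Nash estimate bounds $\phi$ in some $C^{0,\gamma}$ up to the boundary, and hence bounds $\eta$ in $C^{1,\gamma}$.

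Suppose that $\eta$ is bounded in $C^{j,\gamma}$ for some $j\ge1$. The estimates for the Dirichlet problem bound $\psi$, and hence $h$, in $C^{j,\gamma}$. The Schauder estimates for the conormal problem then bound $\phi$ in $C^{j,\gamma}$, and hence $\eta$ in $C^{j+1,\gamma}$. All these estimates are local, so the lemma follows by induction. \qed

\end{document}
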